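\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{conjecture}[proposition]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Zc}{\mathcal{Z}}

\begin{document}

\title{Characterizing polynomial ellipsoids without pseudoconvexity}
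\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smoothly bounded domain in $\Cb^d$ is biholomorphic to a polynomial ellipsoid if and only if the limit set of its automorphism group contains a point lying on no analytic disc in the boundary. The whole boundary then has finite type. No convexity, pseudoconvexity, or type condition is assumed. This proves the conjectures of Bedford--Pinchuk and Greene--Krantz for all smoothly bounded domains without discs in the boundary. In particular it classifies, in every dimension, the bounded domains with real analytic boundary and non-compact automorphism group.
\end{abstract}
\maketitle

\section{Introduction}

For a bounded domain $\Omega\subset\Cb^d$, $d\geq2$, write $\Aut(\Omega)$ for the group of its biholomorphic self-maps. Once the boundary is smooth, non-compactness of this group is a severe restriction. The model result is:

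\begin{theorem}[Wong and Rosay \cite{W77,R79}]
A bounded strongly pseudoconvex domain with non-compact automorphism group is biholomorphic to the ball.
\end{theorem}

Without strong pseudoconvexity there are more examples. Call a real polynomial $P$ on $\Cb^{d-1}$ \emph{balanced} if there are positive integers $m_k$ such that each of its monomials $z^\alpha\overline z^\beta$ satisfies $\sum\alpha_k/m_k=\sum\beta_k/m_k=1$.

\begin{definition}
A \emph{polynomial ellipsoid} is a domain
\[
\Ec=\{(w,z)\in\Cb\times\Cb^{d-1}:|w|^2+P(z)<1\}
\]
with $P$ balanced.
\end{definition}

A Cayley transform identifies $\Ec$ with $\{\Real w>P(z)\}$. For $\Real t\geq0$ the maps
\begin{equation}\label{eq:modelflow}
(w,z)\mapsto\left(1-\frac{1-w}{1+t(1-w)},\ \Big(\frac{z_k}{(1+t(1-w))^{1/m_k}}\Big)_k\right)
\end{equation}
send $\Ec$ into itself, and for imaginary $t$ they form a non-compact group of automorphisms. If $P>0$ away from the origin, then $\Ec$ is bounded with real analytic boundary. Otherwise it contains a non-constant entire curve. When $d\geq3$ a bounded polynomial ellipsoid need not be pseudoconvex \cite{FIK96}.

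The \emph{limit set} $\Lc(\Omega)\subset\partial\Omega$ consists of the boundary accumulation points of all orbits of $\Aut(\Omega)$. It is non-empty exactly when $\Aut(\Omega)$ is non-compact. Two conjectures have guided the subject, see the survey \cite{IK99}.

\begin{conjecture}\label{conj}
Suppose $\Omega$ is a bounded domain with $C^\infty$ boundary and non-compact automorphism group.
\begin{enumerate}
\item (Bedford--Pinchuk \cite{BP94}) $\Omega$ is biholomorphic to a polynomial ellipsoid.
\item (Greene--Krantz \cite{GK93}) Every point of $\Lc(\Omega)$ has finite type in the sense of D'Angelo.
\end{enumerate}
\end{conjecture}

Bedford and Pinchuk proved (1) for pseudoconvex domains of finite type whose Levi form has corank at most one \cite{BP91}, for convex domains of finite type \cite{BP94}, and for domains in $\Cb^2$ with real analytic boundary \cite{BP98}. A local version of the last result is due to Verma \cite{V09}. Boundary points fixed by contracting or hyperbolic automorphisms are treated in \cite{KY11,K12}. Zimmer found that for convex domains the finite type assumption can be traded for a condition on the limit set:

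\begin{theorem}\cite{Z15}\label{thm:Z}
A bounded convex domain with $C^\infty$ boundary is biholomorphic to a polynomial ellipsoid exactly when its limit set meets two different closed complex faces.
\end{theorem}

He later showed that a pseudoconvex domain of finite type with two limit points has a weighted homogeneous polynomial model \cite{Z17}. Here we give a characterization by the limit set which is valid for all smoothly bounded domains. By an \emph{analytic disc} we mean the image of a non-constant holomorphic map of the unit disc.

\begin{theorem}\label{thm:main}
For a bounded domain $\Omega\subset\Cb^d$ with $C^\infty$ boundary the following are equivalent:
\begin{enumerate}
\item some point of $\Lc(\Omega)$ lies on no analytic disc in $\partial\Omega$,
\item $\Aut(\Omega)$ is non-compact and every point of $\partial\Omega$ has finite type,
\item $\Omega$ is biholomorphic to a polynomial ellipsoid.
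\end{enumerate}
\end{theorem}

\begin{corollary}
Both parts of Conjecture~\ref{conj} hold when $\partial\Omega$ contains no analytic disc. For an arbitrary smoothly bounded domain, part (1) holds if and only if part (2) does.
\end{corollary}

A compact real analytic set in $\Cb^d$ contains no analytic disc \cite{DF78}. Hence:

\begin{corollary}
A bounded domain in $\Cb^d$ with real analytic boundary has non-compact automorphism group if and only if it is biholomorphic to a polynomial ellipsoid.
\end{corollary}

\begin{remark}
Condition (1) concerns a single point, and a priori allows the boundary to have infinite type there. We do not prove Conjecture~\ref{conj} in full. When every limit point lies on a disc in the boundary, our argument applies only under the hypothesis of Theorem~\ref{thm:exist} below.
\end{remark}

\section{Outline of the proof of Theorem~\ref{thm:main}}

Let $\delta$ be the distance to the boundary (smoothed as in Section~\ref{sec:prelim}) and let $J$ denote the complex Jacobian determinant. The next definition isolates three properties of the flow \eqref{eq:modelflow}.

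\begin{definition}
A holomorphic vector field $X\not\equiv0$ on $\Omega$ is a \emph{translation field} if, for some $c,C,N>0$,
\begin{itemize}
\item[(T1)] its flow $\Phi_t:\Omega\to\Omega$ is defined for all complex $t$ with $\Real t\geq0$,
\item[(T2)] $|X|\leq C\delta^{-N}$,
\item[(T3)] $|J\Phi_t(z)|\geq c\,\delta(z)^N(1+|t|)^{-N}$ for all $z\in\Omega$ and $\Real t\geq0$.
\end{itemize}
\end{definition}

Theorem~\ref{thm:main} will follow from two results about a bounded domain $\Omega$ with $C^\infty$ boundary.

\begin{theorem}\label{thm:exist}
Suppose $\varphi_j\in\Aut(\Omega)$ converges locally uniformly to $\varphi:\Omega\to\partial\Omega$, and the inward unit normal at $\varphi(z)$ does not depend on $z$. Then $\Omega$ has a translation field.
\end{theorem}

\begin{theorem}\label{thm:rigid}
If $\Omega$ has a translation field, then $\Omega$ is biholomorphic to a polynomial ellipsoid and every point of $\partial\Omega$ has finite type.
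\end{theorem}

The hypothesis on the normal holds when $\varphi$ is constant. By the maximum principle it also holds when $\Omega$ is convex, so these two theorems contain the difficult direction of Theorem~\ref{thm:Z}.

The plan of producing a parabolic vector field by scaling and studying it at its fixed point is due to Bedford and Pinchuk \cite{BP91,BP94}; see also Frankel \cite{F89}. In our setting there is no plurisubharmonic barrier, no regularity theorem for automorphisms, and at first no fixed point. The steps are as follows.
\begin{enumerate}
\item A Harnack inequality on envelopes of holomorphy replaces the barrier and gives Theorem~\ref{thm:exist} (Sections~\ref{sec:prelim} and~\ref{sec:field}).
\item A translation field is smooth up to the boundary (Section~\ref{sec:reg}).
\item It has exactly one zero, of order two (Section~\ref{sec:zeros}). We prove that the remaining zeros would be swept out by analytic discs, which the maximum principle forbids.
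\item The quadratic part at the zero determines weights in $(0,1]$ (Section~\ref{sec:quad}).
\item Following the flow to $t=+i\infty$ and to $t=-i\infty$ gives two polynomial models of $\Omega$. They must agree, and this forces the polynomial to be balanced (Section~\ref{sec:model}).
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
From now on $\Omega\subset\Cb^d$ is a bounded domain with $C^\infty$ boundary.
\begin{enumerate}
\item $\delta=\delta_\Omega$ is a smooth $1$-Lipschitz function on $\Cb^d$ with $\Omega=\{\delta>0\}$ and $\delta\leq1/2$, equal to the signed distance near $\partial\Omega$. For $z$ near $\partial\Omega$ the closest boundary point is $z^*$. The inward unit normal at $q\in\partial\Omega$ is $n_q$.
\item $B(z,r)$ is a Euclidean ball, $\lambda B$ is the concentric dilate of a ball $B$, and $\Delta_r=B(0,r)\subset\Cb$.
\item A $\Cb^d$-valued function $X$ acts on functions as $\sum X_k\partial/\partial z_k$. Its flow solves $\partial_t\Phi_t=X\circ\Phi_t$, so a real function $u$ has derivative $2\Real Xu$ in real time.
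\item $C,N$ denote large and $c$ small positive constants which may change from line to line.
\end{enumerate}

\subsection{Envelopes of holomorphy}
We use the following standard facts, see \cite[Section 5.4]{H90}. A bounded domain $U$ has an envelope of holomorphy $\widetilde U$, which is a Stein Riemann domain over $\Cb^d$. Holomorphic functions extend to $\widetilde U$ with the same range. The extension operator is continuous, and holomorphic maps into Stein manifolds extend as well.

Let $\rho_U$ be the boundary distance of $\widetilde U$, restricted to $U$. If $U$ is disconnected we work on each component. Then $-\log\rho_U$ is plurisubharmonic, $\rho_U$ is $1$-Lipschitz along segments in $U$, and $\|dg\|\leq C\sup|g|/\rho_U$ for $g$ holomorphic on $U$.

\subsection{Two Harnack inequalities}
The first uses inward translation, as in the construction of bounded exhaustion functions in \cite{KR81,Ha08}.

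\begin{lemma}\label{lem:harnack}
There are $\theta,c\in(0,1/10)$ depending only on $\Omega$ with the following property. Let $B\subset\Cb^m$ be a ball, $f:\theta^{-1}B\to\Omega$ holomorphic, and $0<r\leq1$. Let $U\subset\Omega$ be an open set containing $\Omega\cap B(f(\zeta),r)$ for all $\zeta\in4B$. If $\rho_U\circ f\geq r$ on $B$, then $\rho_U\circ f\geq cr$ on $3B$.
\end{lemma}

\begin{proof}
This is clear if $\delta\circ f\geq\theta$ on $4B$. Otherwise, by the Cauchy estimates, $f(4B)$ lies within $C\theta$ of some $q\in\partial\Omega$. For $\theta$ small we then have $\delta(f+tn_q)>t/2$ on $4B$ for $0\leq t\leq\theta$. Put $\tau=cr$. The function
\[
u=\log\big(2\rho_U(f+\tau n_q)/\tau\big)
\]
is non-negative and plurisuperharmonic on $4B$, and $u\geq\log(1/c)$ on $B$. If $c$ is small this forces $u\geq\log4$ on $3B$. There $\rho_U\circ f\geq2\tau-\tau$.
\end{proof}

A \emph{chain} in a domain $D$ is a sequence of balls with $B_{i+1}\subset3B_i$ and $\theta^{-1}B_i\subset D$. Along a chain of length $k$ the lemma loses a factor $c^k$.

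\begin{corollary}\label{cor:distortion}
Let $D$ be a smoothly bounded domain and $B\subset D$ a closed ball. There are $c,C,N$ such that every biholomorphism $F:D\to\Omega$ satisfies
\[
\|(dF)^{-1}\|\leq C\epsilon^{-1}\delta_D^{-N},\qquad \delta\circ F\geq c\,\epsilon\,\delta_D^N,\qquad\text{where }\epsilon=\min_B\delta\circ F.
\]
\end{corollary}

\begin{proof}
A point $z\in D$ is reached from inside $B$ by a chain of length $O(\log(1/\delta_D(z)))$. So $\rho_\Omega\circ F\geq c\epsilon\delta_D^N$, and the Cauchy estimate for $F^{-1}$ gives the first inequality. Lifting segments through $F$ then shows that $F(B(z,\delta_D(z)/2))$ contains a ball about $F(z)$ of radius $c\epsilon\delta_D(z)^{N+1}$.
\end{proof}

The second inequality is the minimum principle applied with $\log(R/|z-z_0|)$.

\begin{lemma}\label{lem:spread}
If $u>0$ is plurisuperharmonic on $B(z_0,R)$ and $u\geq s$ on $B(z_0,\kappa R)$, where $\kappa\leq1/2$, then $u\geq s\log2/\log(1/\kappa)$ on $B(z_0,R/2)$.
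\end{lemma}

\section{Finding a translation field}\label{sec:field}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $\nu$ be the common normal. Fix a closed ball $B\subset\Omega$ and put
\[
\psi_j=\varphi_j^{-1},\qquad\epsilon_j=\min_B\delta\circ\varphi_j\to0,\qquad M_j=\epsilon_j(d\varphi_j)^{-1}.
\]
By Corollary~\ref{cor:distortion}, $\|M_j\|\leq C\delta^{-N}$ and $\delta\circ\varphi_j\geq c\epsilon_j\delta^N$. After passing to a subsequence, $M_j\nu$ converges to a holomorphic vector field $X$ satisfying (T2).

Choose $z_j\in B$ with $\delta(\varphi_j(z_j))=\epsilon_j$. The curve $t\mapsto\psi_j(\varphi_j(z_j)-\epsilon_jt\nu)$ is a trajectory of $-M_j\nu$ which leaves every compact set before time $2$. Hence $X\not\equiv0$.

For any unit vectors $\nu_j\to\nu$, the flow $\psi_j(\varphi_j(z)+\epsilon_jt\nu_j)$ of $M_j\nu_j$ is defined, for large $j$, on any given compact subset of $\{(z,t):\Real t>-c\delta(z)^N\}$. These bounded maps converge to a map $\Phi_t(z)$, since near $t=0$ every limit is the flow of $X$. By Hurwitz's theorem $J\Phi_t$ never vanishes. So $\Phi_t$ is open and takes values in the interior of $\overline\Omega$, which is $\Omega$. This is (T1).

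To prove (T3), fix $z\in\Omega$. Put $w_j=\varphi_j(z)$, $\nu_j=n_{w_j^*}$, and $F(t)=\psi_j(w_j+\epsilon_jt\nu_j)$. Choose $\kappa=c\delta(z)^N$ so small that $\delta(w_j)\geq\kappa\epsilon_j$, that $\delta\circ F\geq\kappa$ on $\Delta_\kappa$, and that $|J\Phi_\kappa(z)|\geq1/2$. For a small $r_0$ depending on $\Omega$, the map $F$ is defined on the $\kappa$-neighborhood of the disc $D_j=\{|\epsilon_jt-r_0|\leq r_0\}$. Consider
\[
f_j(t)=\frac{J\psi_j(w_j+\epsilon_j\kappa\nu_j)}{J\psi_j(w_j+\epsilon_jt\nu_j)}.
\]
We claim that $|f_j(t)|\leq\Lambda^N$ for $t\in\partial D_j$, where $\Lambda=(2+|t|)/\kappa$.

Join $0$ to $t$ by a chain of $O(\log\Lambda)$ discs $B_i$ with $B_0\subset\Delta_\kappa$ and $4B_i\subset\Delta_{C\Lambda}$. Each point of each $4B_i$ is reached by a chain of comparable length, so $\rho_\Omega\circ F\geq\Lambda^{-N}$ on $\bigcup4B_i$. In particular $|J\varphi_j(F(t))|\leq\Lambda^N$. Together with the Cauchy estimate for the numerator, this proves the claim when $\epsilon_j\geq\Lambda^{-4}$.

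When $\epsilon_j<\Lambda^{-4}$, let $U=\{y\in\Omega:|\varphi_j(y)-w_j|<\Lambda^{-2}\}$. We have $\Real t=\epsilon_j|t|^2/2r_0$. So translation by $\epsilon_j(\kappa-t)\nu_j$ increases $\delta$ on $\varphi_j(U)$ by at least $\epsilon_j(\kappa-\Real t-C\kappa/\Lambda)>0$. Thus
\[
G=\psi_j\big(\varphi_j+\epsilon_j(\kappa-t)\nu_j\big)
\]
is a bounded holomorphic map on $U$, and $JG(F(t))=f_j(t)$. For $t'\in\bigcup4B_i$, the bound on $\rho_\Omega$ shows that $\varphi_j$ is $\Lambda^N$-Lipschitz on $\Omega\cap B(F(t'),\Lambda^{-N})$. After increasing $N$, these sets therefore lie in $U$. Applying Lemma~\ref{lem:harnack} to $U$ along the chain gives $\rho_U(F(t))\geq\Lambda^{-N}$, and the claim follows.

The maximum principle for $f_j(t)/(2+t)^N$ extends the bound to $D_j$. Since $f_j(t)\to J\Phi_\kappa(z)/J\Phi_t(z)$ for $\Real t>0$, we obtain (T3).
\end{proof}

From here until the end of Section~\ref{sec:model}, $X$ is an arbitrary translation field on $\Omega$. The maps $\Phi_t$ are injective, and $\Phi_{it}\in\Aut(\Omega)$ for real $t$. Both $X$ and its flow extend to $\widetilde\Omega$. Define
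\[
v(z)=\sup\{s\geq0:z\in\Phi_s(\widetilde\Omega)\},\qquad v_*(z)=\inf_{B(z,\delta(z)/2)}v\quad(z\in\Omega).
\]
Then $v>0$ and $v\circ\Phi_t=v+\Real t$. The orbit $t\mapsto\Phi_t(z)$ continues to a uniformly bounded $\Cb^d$-valued map on $\{\Real t>-v(z)\}$, which we denote in the same way. In particular
\begin{equation}\label{eq:Xv}
|X|\leq C/v.
\end{equation}

\begin{lemma}\label{lem:v}\
\begin{enumerate}
\item $X$ has no zero in $\widetilde\Omega$, and $v$ is finite and plurisuperharmonic.
\item $v_*\leq C/\delta$.
\item Suppose $\delta(y)\geq\tau>0$, $\Real t\geq0$, and $|t|\leq\tau^{-2}$. Then $\delta(\Phi_ty)\geq\tau^N$ and
\[
v_*(\Phi_ty)\geq c\Big(\Real t+\inf_{B(y,\tau)}v\Big)\Big/\log(1/\tau).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $X(z)=0$. Then $d\Phi_t(z)=\exp(t\,dX(z))$ is bounded for $\Real t\geq0$. So $dX(z)$ is diagonalizable with eigenvalues in $(-\infty,0]$. Since $z$ lies in the holomorphic hull of a compact subset of $\Omega$, (T3) shows that $1/J\Phi_t(z)$ grows polynomially. Hence $dX(z)=0$. The first non-zero Taylor term of $X$ now produces a term of $\Phi_t$ which grows linearly in $t$, contradicting boundedness.

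The map $(y,t)\mapsto(\Phi_ty,t)$ identifies the Stein manifold $\widetilde\Omega\times\{\Real t>0\}$ with $\{(z,t):0<\Real t<v(z)\}$. By Hartogs' theorem $-v$ is plurisubharmonic.

(2) For $z$ near $\partial\Omega$ let $z'=z+r_0n_{z^*}$. The minimum principle on the normal disc with center $z'$ and radius $r_0+\delta(z)$ gives $v(z')\geq c\delta(z)v_*(z)$. By (1) and \eqref{eq:Xv}, $v(z')\leq C$.

(3) By (T3), the Cauchy estimates, and the inverse function theorem, $\Phi_t(B(y,\tau))$ contains $B(\Phi_ty,\tau^N)$. Now apply Lemma~\ref{lem:spread}.
\end{proof}

\section{Boundary regularity}\label{sec:reg}

\begin{theorem}\label{thm:smooth}
$X$ extends smoothly to $\overline\Omega$.
\end{theorem}

The use of the Bergman space to study the regularity of complete vector fields goes back to Bedford \cite{Be85}; see also Barrett \cite{Ba86}. We give a direct proof which needs no hypothesis on the Bergman projection. Put $m_k=\max_{|\alpha|=k}|\partial^\alpha X|$. We first control the normal components.

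\begin{lemma}\label{lem:normal}
If $|\alpha|=k$, then $|(\partial^\alpha X)\delta|\leq C_k\big(1+\delta m_k+\sum_{i<k}m_i\big)$ near $\partial\Omega$.
\end{lemma}

\begin{proof}
We begin by recalling boundary values, see \cite{B81,St84}. Let $f$ be holomorphic with $|f|\leq C\delta^{-N}$. Let $\chi\in C^\infty(\overline\Omega)$ be supported near a boundary point at which $\nu$ points inward. Set
\[
[f,\chi]=\lim_{\epsilon\downarrow0}\int_\Omega f(z+\epsilon\nu)\chi(z).
\]
Without changing these integrals, we can subtract from $\chi$ a term $\overline\nu(\delta\chi_1)$ so that the difference vanishes to order $N$ on $\partial\Omega$. So the limit exists, does not depend on $\nu$, and is continuous under pointwise convergence of $f$ with a uniform bound $C\delta^{-N}$. A partition of unity extends it to all $\chi\in C^\infty(\overline\Omega)$. For $f\in L^2$ it is the usual integral. By Stokes' theorem, $X\delta$ has a distributional boundary value $\beta$, and $[\Div(fX),\overline g]=-\beta(f\overline g)$ for holomorphic polynomials $f,g$.

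\emph{Step 1: $\beta$ is real.} The operators $U_tf=(f\circ\Phi_{it})J\Phi_{it}$ form a unitary group on the Bergman space. Let $f$ be a polynomial. By (T2), $t\mapsto U_tf(z)$ is holomorphic and uniformly bounded for $|t|<c\delta(z)^N$. For real $t$ it is at most $C\delta(z)^{-d}$. Hence $|U_tf-f|\leq C|t|\delta^{-N}$ for all real $t$. We may therefore differentiate $\langle U_tf,g\rangle=\langle f,U_{-t}g\rangle$ at $t=0$. This gives $\beta(f\overline g)=\overline\beta(f\overline g)$. The products $f\overline g$ span a dense subspace of $C^\infty(\partial\Omega)$, so $\beta$ is real.

\emph{Step 2: reflection.} Near a boundary point, slice $\Omega$ by the complex lines parallel to an inward vector $\nu$. The boundary values on the slices depend continuously on the slice, so each of them is real. Parametrize the slices by a smooth family of maps of the upper half disc which send the real axis to $\partial\Omega$ and whose $\overline\partial$ vanishes to infinite order there. Extend $\partial\delta|_{\partial\Omega}$ along the slices to a covector $b$ with the same property, and let $u=b(X)$.

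By (T2), $\overline\partial u$ is smooth and vanishes to infinite order on the real axis. Let $\chi$ be a cutoff which is real on the axis and whose $\overline\partial$ vanishes to infinite order there. Stokes' theorem shows that $\int(\chi u)(x+i0)e^{i\xi x}dx$ decays rapidly as $\xi\to+\infty$. By Step 1 it does so as $\xi\to-\infty$ too. So the boundary value of $u$ is smooth, and by the Cauchy--Pompeiu formula $u$ is smooth up to the axis. All bounds are uniform in the slice.

Thus $|\nu^k(b(X))|\leq C_k$. Since $b-\partial\delta=O(\delta)$, Leibniz's rule gives the required estimate for $\nu^kX$. Finally, each $\partial^\alpha$ is a linear combination of operators $\nu^k$ with $\nu$ inward.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
By integration along normals it suffices to bound $\delta^2m_k$ for every $k$. Suppose this fails for some $k$. Choose $N$ so that $\delta^Nm_k\to0$ at $\partial\Omega$, and let $W_\epsilon(t)=t^2\min(1,t/\epsilon)^N$. Fix $a>0$ and let
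\[
S_\epsilon=\max_\Omega m_k\,W_\epsilon(\delta)\,e^{a|z|^2}
\]
be attained at $z_\epsilon$. As $\epsilon\to0$ we have $S_\epsilon\to\infty$ and $\delta(z_\epsilon)\to0$.

Integrate along normals, using that $W_\epsilon(t)/t^2$ is non-decreasing. For $\delta$ small in terms of $a$ this gives
\[
1+\delta m_k+\sum_{i<k}m_i\leq C\delta\,S_\epsilon e^{-a|z|^2}/W_\epsilon(\delta).
\]
Here and in the rest of the proof, $C$ is independent of $a$ and $\epsilon$. Choose $\alpha$ realizing $m_k(z_\epsilon)$ and put
\[
Z(z)=e^{2a\langle z-z_\epsilon,z_\epsilon\rangle}\,\partial^\alpha X(z)/m_k(z_\epsilon).
\]
Then $|Z(z_\epsilon)|=1$. For small $\epsilon$, on the set where $1/2\leq\delta/\delta(z_\epsilon)\leq2$, maximality and Lemma~\ref{lem:normal} give
\[
|Z|\leq Ce^{-a|z-z_\epsilon|^2},\qquad|Z\delta|\leq C\delta.
\]
So the complex trajectory $\sigma$ of $Z$ through $z_\epsilon$ stays in this set on a disc whose radius is independent of $a$. On that disc $|\sigma'|\leq Ce^{-a|\sigma-\sigma(0)|^2}$, while $|\sigma'(0)|=1$. By the Cauchy estimate for $\sigma''$, there is a $\zeta>0$ independent of $a$ with $|\sigma'(\zeta)|\geq1/2$ and $|\sigma(\zeta)-\sigma(0)|\geq\zeta/2$. For large $a$ this is a contradiction.
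\end{proof}

\section{The zeros of a translation field}\label{sec:zeros}

Extend $X$ smoothly to $\Cb^d$. Then $\overline\partial X$ and its derivatives are $O(|\delta|^k)$ for every $k$, and the maps $\Phi_t$ are smooth on $\overline\Omega$. Let $\Zc\subset\partial\Omega$ be the zero set of $X$ in $\overline\Omega$, and let $\Zc_0=\{q\in\Zc:dX(q)=0\}$.

\begin{theorem}\label{thm:zero}
$\Zc=\Zc_0$ consists of one point $p$, and $\Phi_t\to p$ uniformly on $\overline\Omega$ as $\Real t\to\infty$.
\end{theorem}

\subsection{Two estimates}
By (T1), the function $\beta=X\delta$ is real and non-negative on $\partial\Omega$. Put $h(z)=\beta(z^*)$. Since $h\geq0$ is smooth, $|\nabla h|\leq C\sqrt h$.

On $\partial\Omega$ we have $\overline\partial\beta=O(|X|)$. So there the normal derivative of $\Real\beta$ is $O(|X|)$, and that of $\Imag\beta$ is $O(\sqrt h+|X|)$. By Taylor's theorem, on both sides of $\partial\Omega$,
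\begin{equation}\label{eq:beta}
|\Real\beta-h|\leq C(|\delta||X|+\mu\delta^2),\qquad\mu(z)=\max_{[z^*,z]}\big(\|dX\|+\|\nabla^2\beta\|\big)\leq C.
\end{equation}
Consequently, along an orbit in real time,
\begin{equation}\label{eq:depth}
\frac{d}{dt}\frac1\delta\leq C\Big(\mu+\frac{|X|}\delta\Big).
\end{equation}

For $y$ near $\partial\Omega$ let $\nu_y(z)=(1+\ell_y(z-y))n_{y^*}$. Here the complex linear form $\ell_y$ is chosen so that $g_y=\Imag(\nu_y\delta)$ vanishes to second order at $y$. Put $Y_y=\nu_yX-X\nu_y$, which on $\Omega$ is the holomorphic field $[\nu_y,X]$. Direct computation gives
\[
Y_y\delta=(\nu_y-\overline\nu_y)\beta-2iXg_y+O(\delta^2).
\]
The real field $i(\nu_y-\overline\nu_y)$ has normal component $O(|g_y|)$. Hence
\begin{equation}\label{eq:Y}
|Y_y\delta|\leq C\big(\sqrt h+|\delta|+|z-y||X|\big).
\end{equation}

\subsection{The growth of $v$ at a zero}
Fix $q\in\Zc$ and set
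\[
a=\limsup_{z\to q}\frac{\log v_*(z)}{\log(1/\delta(z))}.
\]
By Lemma~\ref{lem:v}, $a\leq1$. We will show that $a=1$. In this subsection all points and parameters run through sequences, and we omit the index.

For $y\in\Omega$ define a norm by $\|e\|_y=\sup_{t\geq0}|d\Phi_t(y)e|$. If $\sigma:\Delta_R\to\Omega$ is holomorphic, then $\|\sigma'(0)\|_{\sigma(0)}\leq C/R$. In particular $\|e\|_y\leq C|e|/\delta(y)$. If $e$ is complex tangent at $y^*$, then $\|e\|_y\leq C|e|/\sqrt{\delta(y)}$.

\begin{lemma}\label{lem:forward}
Suppose $y\to q$, $\delta(y)\geq\tau$, and $\|X(y)\|_y\leq\tau^{b-o(1)}$, where $0<b\leq1$. Then $a\geq b$. In particular $a\geq1/2$.
\end{lemma}

\begin{proof}
Let $0<b'<b$ and $s=\tau^{-b'}$. Since $|X(\Phi_ty)|\leq\|X(y)\|_y$, the length of the orbit of $y$ over $[0,s]$ tends to zero. So $\Phi_sy\to q$, and $\delta(\Phi_sy)\geq c\tau$ by \eqref{eq:depth}. Lemma~\ref{lem:v} gives $v_*(\Phi_sy)\geq cs/\log(1/\tau)$. Thus $a\geq b'$.

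For the last assertion take $y=q+\tau n_q$. Then $X(y)=\tau Y_q(q)+O(\tau^2)$, and $Y_q(q)$ is complex tangent by \eqref{eq:Y}.
\end{proof}

\begin{lemma}\label{lem:leaf}
Suppose $y\to q$, $\tau/2\leq\delta(y)\leq2\tau$, and $v\geq\tau^{-a+o(1)}$ on $B(y,\tau/4)$. Then for each $\epsilon>0$ we have $|\delta(\Phi_ty)|\leq\tau^{1-o(1)}$ for all complex $t$ with $|t|\leq\tau^{-a+\epsilon}$. Moreover $h(y)\leq\tau^{1+a-o(1)}$.
\end{lemma}

\begin{proof}
Let $T=\tau^{-a+\epsilon}$ and $u(t)=\delta(\Phi_ty)$. The orbit of $y$ is bounded and holomorphic on a disc of radius $\tau^{-a+o(1)}$. So on $\Delta_T$ we have $\Phi_ty\to q$, and $u$ differs by $O(\tau)$ from a polynomial in $t,\overline t$ whose degree depends only on $\epsilon$.

On the half disc $\Real t\geq0$, Lemma~\ref{lem:v} gives $v_*(\Phi_ty)\geq\tau^{-a+o(1)}$. By the definition of $a$ this forces $0\leq u\leq\tau^{1-o(1)}$ there. Norms on polynomials of fixed degree are equivalent. So the bound on $|u|$ holds on all of $\Delta_T$, and $|\nabla u(0)|\leq\tau^{1-o(1)}/T$. Now use \eqref{eq:Xv} and \eqref{eq:beta}, and let $\epsilon\to0$.
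\end{proof}

Choose a sequence $z\to q$ with $v_*(z)=\tau^{-a+o(1)}$, where $\tau=\delta(z)$. Let $\sigma$ be the complex trajectory of $Y_z$ through $z$.

\begin{lemma}\label{lem:disc}
Let $(1-a)/2<\gamma<1$ and $R=\tau^\gamma$. For small $\tau$, $\sigma$ maps $\Delta_R$ into $\Omega$, and $|X\circ\sigma|\leq\tau^{a-o(1)}$ on $\Delta_{R/2}$.
\end{lemma}

\begin{proof}
Let $r\leq R$ be the largest radius such that $\sigma$ is defined on $\Delta_r$ and satisfies $|\delta\circ\sigma-\tau|\leq\tau/2$ there. Then $r\geq c\tau$. Apply Lemma~\ref{lem:spread} to $v(\sigma+e)$ for $|e|<\tau/4$. It shows that $v\geq\tau^{-a+o(1)}$ on $B(\sigma(\zeta),\tau/4)$ for $\zeta\in\Delta_{r/2}$. So on $\Delta_{r/2}$ we have $|X\circ\sigma|\leq\tau^{a-o(1)}$, and Lemma~\ref{lem:leaf} applies. By \eqref{eq:Y},
\[
|\delta\circ\sigma-\tau|\leq R\,\tau^{-o(1)}\big(\tau^{(1+a)/2}+R\tau^a\big)=o(\tau)\quad\text{on }\Delta_{r/2}.
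\]
The derivatives of $\delta\circ\sigma$ of each order are uniformly bounded. So on $\Delta_r$ this function is within $o(\tau)$ of a polynomial of fixed degree. It follows that $\delta\circ\sigma-\tau=o(\tau)$ on all of $\Delta_r$, whence $r=R$.
\end{proof}

\begin{lemma}\label{lem:one}
$a=1$.
\end{lemma}

\begin{proof}
Suppose $a<1$. Put $\gamma=2(1-a)/3$, $\tau'=\tau^{a+\gamma}$, and $y=z+\tau'n_{z^*}$. Then
\[
X(y)=X(z)+\tau'Y_z(z)+O(\tau'|X(z)|+\tau'^2).
\]
Translate the discs of Lemmas~\ref{lem:leaf} and~\ref{lem:disc} through $z$ by $\tau'n_{z^*}$. Since $a+\gamma<1$, the translates lie in $\Omega$. Hence $\|X(z)\|_y\leq\tau^{a-o(1)}$ and $\|Y_z(z)\|_y\leq C\tau^{-\gamma}$. So $\|X(y)\|_y\leq\tau^{a-o(1)}$. As $\delta(y)\geq\tau'$, Lemma~\ref{lem:forward} gives $a\geq a/(a+\gamma)>a$, which is absurd.
\end{proof}

\subsection{Zeros of order one}

\begin{proposition}\label{prop:discs}
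Every $q\in\Zc\setminus\Zc_0$ is the center of an analytic disc contained in $\Zc$.
\end{proposition}

\begin{proof}
Keep the sequence $z\to q$, now with $a=1$. On complex tangential discs of radius $c\sqrt\tau$ about $z$, Lemma~\ref{lem:spread} gives $|X|\leq\tau^{1-o(1)}$. So $dX(q)$ vanishes on the complex tangent space. Writing $Y=Y_q$, we conclude that $Y(q)=dX(q)n_q\neq0$. Next, Lemma~\ref{lem:disc} with arbitrarily small $\gamma$ and the Cauchy estimates give $(Y_z^kX)(z)\to0$. Thus $(Y^kX)(q)=0$ for every $k$.

For small $\zeta\in\Cb$ let $\sigma(\zeta)$ be the image of $q$ under the time one map of $\zeta Y$. Then $u=X\circ\sigma$ is smooth and vanishes to infinite order at $0$. Put $M(\zeta)=\max_{0\leq s\leq1}|u(s\zeta)|$.

By \eqref{eq:beta} and \eqref{eq:Y}, $|Y\delta|\leq C(\sqrt{|X|}+|\delta|)$. So Gronwall's inequality gives $|\delta\circ\sigma|\leq C\sqrt M$. Since $\overline\partial X$ and $\overline\partial Y$ are $O(\delta^2)$, the variational equation then gives
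\[
|\overline\partial\sigma|+|\overline\partial u|\leq CM.
\]
We finish with a version of Carleman's unique continuation argument. Let $S_k=\sup_{\Delta_r}|u/\zeta^k|$. The Cauchy--Pompeiu formula for $u/\zeta^k$ yields $S_k\leq Cr^{-k}+CrS_k$, with $C$ independent of $k$. So for small $r$ we have $|u(\zeta)|\leq2C(|\zeta|/r)^k$ for all $k$, that is, $u=0$ on $\Delta_r$. Hence $\sigma$ is holomorphic there, with image in $\Zc$.
\end{proof}

\subsection{Zeros of order two}
Let $p\in\Zc_0$. Use unitary coordinates $(w,z)\in\Cb\times\Cb^{d-1}$ with $p=0$ and $n_p=e_1$, and let $Q$ be the quadratic part of $X$. Then $\beta=Q_1/2+O(3)$, where $O(k)$ denotes terms vanishing to order $k$. So the holomorphic polynomial $Q_1$ is non-negative on $\{\Real w=0\}$. This means that $Q_1=-\kappa w^2$ with $\kappa\geq0$. The next lemma is in the spirit of the Burns--Krantz theorem \cite{BK94}.

\begin{lemma}\label{lem:BK}
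$\kappa>0$.
\end{lemma}

\begin{proof}
Otherwise $\|X(\tau e_1)\|_{\tau e_1}\leq C\tau^{3/2}$, and the function $\mu$ in \eqref{eq:beta} is at most $Cr$ on $B(p,r)$. Up to time $s=\tau^{-5/4}$, the orbit of $\tau e_1$ therefore stays in $B(p,C\tau^{1/4})$. By \eqref{eq:depth}, its endpoint has $\delta\geq c\tau$. By Lemma~\ref{lem:v}(3), $v_*\geq cs/\log(1/\tau)$ at that point. This contradicts Lemma~\ref{lem:v}(2).
\end{proof}

\begin{proposition}\label{prop:finite}
$\Zc_0$ is finite.
\end{proposition}

Compare \cite{GR07}, where the zero set of a scalar function with $|\overline\partial f|\leq C|f|$ is shown to be analytic.

\begin{proof}
Near $p\in\Zc_0$ we can write $\Imag\beta=\lambda\delta$, with $\lambda$ smooth and $\lambda=-\kappa\Imag w+O(2)$. Let $T$ be the real vector field obtained by multiplying $\nabla\delta$ by $i$. Then $T\Imag\beta=(T\lambda)\delta$, and $T\lambda(p)\neq0$. Put $F=(X,\partial X)$. Since $|T\beta|\leq C(|F|+\delta^2)$, we get $|\delta|\leq C|F|$ on a full neighborhood of $p$.

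On this neighborhood the zero set of $F$ is therefore $\Zc_0$, and $|\overline\partial F|+|\partial\overline\partial F|\leq C|F|^2$. The Levi form of $\log(|F|^2+\epsilon)$ is bounded below by
\[
-C\,\frac{|\partial F||\overline\partial F|+|F||\partial\overline\partial F|}{|F|^2+\epsilon}\geq-C.
\]
Thus $\log|F|+C|\cdot|^2$ is plurisubharmonic. Its Lelong number is at least $1$ on $\Zc_0$ and is $0$ elsewhere. By Siu's theorem \cite{S74}, the set where the Lelong number of a plurisubharmonic function is at least $1$ is analytic. So $\Zc_0$ is a compact analytic subset of $\Cb^d$, and hence finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Suppose $\Zc\neq\Zc_0$. Choose a holomorphic polynomial $f$ which vanishes on $\Zc_0$ but not on all of $\Zc$. Then $\log|f|+|\cdot|^2$ attains its maximum over $\Zc$ outside $\Zc_0$, contradicting Proposition~\ref{prop:discs}. So $\Zc=\Zc_0$ is finite. By \eqref{eq:Xv}, $\Zc$ is the intersection of the decreasing compact connected sets $\Phi_s(\overline\Omega)$. It is therefore a single point.
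\end{proof}

\section{The quadratic part}\label{sec:quad}

Choose local holomorphic coordinates $(w,z)$ centered at $p$, with $z=(z_2,\dots,z_d)$ and $x=\Imag w$, in which
\[
\Omega=\{r>0\},\qquad r=\Real w-\phi(x,z),\qquad\phi=L(z,\overline z)+O(3).
\]
The Hermitian form $L$ is non-negative. Indeed, otherwise all holomorphic functions on $\Omega$ would extend across $p$, and $X$ would have a zero in $\widetilde\Omega$. Let $\Nc=\ker L$ and split $z=(z',z'')$ with $z''\in\Nc$. By Lemma~\ref{lem:BK}, after multiplying $X$ by a positive constant its quadratic part is
\[
Q=\big(-w^2,\ w^2b-wAz+R(z)\big),
\]
where $b$ is a vector, $A$ is a matrix, and $R$ is quadratic.

\begin{proposition}\label{prop:weights}
$A$ preserves $\Nc$. Its eigenvalues on $\Nc$ have real part in $(0,1)$, and the remaining eigenvalues have real part $1$.
\end{proposition}

We will twice use the following observation. On $B(\tau e_1,\tau/2)$ we have $|X|\leq C\tau^2$, so $v\geq c/\tau$ on $B(\tau e_1,\tau/4)$. Suppose $\Omega$ contains a polydisc $\{w=\tau,\ |z_k|<r_k\}$. Then Lemma~\ref{lem:spread}, applied on lines through its center, gives
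\begin{equation}\label{eq:polydisc}
|X|\leq C\tau\log(1/\tau)\quad\text{on }\{w=\tau,\ |z_k|<r_k/2\}.
\end{equation}

\begin{lemma}\label{lem:Q}
$R$ takes values in $\Nc$ and depends only on $z'$. Moreover $\Real L(Az,\overline z)=L(z,\overline z)$.
\end{lemma}

\begin{proof}
Let $K$ be the cubic part of $X_1$. On $\partial\Omega$,
\[
Xr=\tfrac12\big(x^2-2ixL(z,\overline z)+K(ix,z)\big)-L\big(-x^2b-ixAz+R(z),\overline z\big)+O(4).
\]
This is real and non-negative. So its cubic part vanishes when $x=0$, which gives $L(R(z),\overline z)=0$. Reality of the terms of type $xz\overline z$ gives the identity for $A$. Finally, apply \eqref{eq:polydisc} with radii $c\tau^{1/2}$ in $z'$ and $c\tau^{1/3}$ in $z''$. It shows that the second $z$-derivatives of $X$ at $\tau e_1$ which involve $z''$ are $O(\tau^{1/6}\log(1/\tau))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weights}]
Polarizing the identity in Lemma~\ref{lem:Q} shows that $A\Nc\subset\Nc$. It also shows that the eigenvalues of the induced map $A'$ on the quotient have real part $1$. Let $A''=A|_\Nc$.

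\emph{The lower bound.} Fix a small $s>0$. Let $y$ and $D$ be the value and the derivative at $e_1$ of the time $s$ map of $Q$. Then $y_1=1/(1+s)$, and by Lemma~\ref{lem:Q} the restriction of $D$ to $\Nc$ is $(1+s)^{-A''}$. Rescaling by $\tau$ gives
\[
\Phi_{s/\tau}(\tau e_1)=\tau y+O(\tau^2),\qquad d\Phi_{s/\tau}(\tau e_1)=D+O(\tau).
\]
Let $T$ be the affine map for which $T\circ\Phi_{s/\tau}$ fixes $\tau e_1$ with derivative exactly $D$. Then
\[
T(\xi)=\xi+\tau(e_1-y)+O(\tau|\xi|+\tau^2),
\]
so $r\circ T\geq r+c\tau$ on a fixed neighborhood of $p$. By Theorem~\ref{thm:zero}, for small $\tau$ the map $T\circ\Phi_{s/\tau}$ sends $\Omega$ into a compact subset of $\Omega$. A fixed point of such a map is attracting. So the eigenvalues of $A''$ have positive real part.

\emph{The upper bound.} Suppose the largest real part $\omega$ of an eigenvalue of $A''$ is at least $1$. Fix a generic $\epsilon\in(0,1/10)$ and put
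\[
S_x=\diag(x,x^{1-\epsilon},x^{1-3\epsilon}),\qquad B=\diag(1,A',A''),
\]
acting on $(w,z',z'')$. By Lemma~\ref{lem:Q}, as $x\downarrow0$,
\[
x^{-1}S_x^{-1}X(S_xy)=-y_1By+O(x^\epsilon)
\]
in $C^1$ on bounded sets. Write a trajectory of $-iX$ as $S_x(i+\eta,y',y'')$ with $\eta$ real, and use $s=\log(1/x)$ as time. The equation for $(\eta,y',y'')$ is an $O(e^{-\epsilon s})$ perturbation of an autonomous equation with a hyperbolic rest point at $0$. The linearization there is
\[
M=\diag(-1,\ 1-\epsilon-A',\ 1-3\epsilon-A'').
\]

We use two standard results of Perron, see \cite[Chapter X]{Ha64}. The first says that such an equation has solutions tending to $0$ with any prescribed small stable component at a large initial time. Prescribing $\eta>0$, we obtain an orbit $\xi(s)=\Phi_{-it(s)}(\xi_0)$ in $\Omega$ with $S_x^{-1}\xi(s)\to ie_1$. In the frame $S_x$, its variational equation is $\dot u=(M+o(1))u$.

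The second says that a linear equation with convergent coefficients has, for each real part of an eigenvalue of the limit, a solution with that exponential rate whose direction approaches the corresponding spectral subspace. Apply it to the adjoint equation. We get a solution of size $x^{1-3\epsilon-\omega+o(1)}$ whose direction approaches the dual of $\Nc$. Its pairing with any solution $u$ is constant. Therefore there are unit vectors $e=e(s)\in\Nc$ such that
\begin{equation}\label{eq:expand}
|d\Phi_{it(s)}(\xi(s))\widehat e|\geq x^{-\omega+o(1)}\quad\text{whenever }\widehat e=e+O(x)e_1.
\end{equation}

On the other hand, $\Imag Xr=(-x+O(2))r$ and $|\xi(s)|\leq x^{0.7}$. Integrating along the orbit gives $r(\xi(s))=x^{2+o(1)}$. Since $\partial r(e)=O(x^{1.4})$, we can choose $\widehat e$ with $\partial r(\widehat e)=0$ at $\xi(s)$. Then
\[
|r(\xi(s)+\zeta\widehat e)-r(\xi(s))|\leq C(x^{0.7}|\zeta|^2+|\zeta|^3).
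\]
So the disc $|\zeta|<x^{0.7}$ lies in $\Omega$. The Cauchy estimate now bounds the left side of \eqref{eq:expand} by $Cx^{-0.7}$, a contradiction.
\end{proof}

\section{Constructing the polynomial model}\label{sec:model}

In this section we prove Theorem~\ref{thm:rigid}.

\subsection{A normal form}
Put $A$ in Jordan form. Give $z_k$ and $\overline z_k$ the weight $\omega_k\in(0,1]$ equal to the real part of the corresponding eigenvalue. Give $w$ and $x$ weight $1$. We may assume that $z'$ consists of the variables $z_k$ of weight $1$. The \emph{weight} of a smooth function is the least weight occurring in its Taylor series, and $\partial/\partial z_k$ has weight $-\omega_k$. A monomial is \emph{pure} if it is holomorphic or antiholomorphic in $z$. We write $\equiv$ for equality modulo pure terms.

\begin{proposition}\label{prop:normalform}
In suitable local holomorphic coordinates the following hold.
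\begin{enumerate}
\item $X=-wE+(\text{weight}>1)$, where
\[
E=w\partial_w+E_0-wb'\partial_{z'}.
\]
Here $b'$ is constant, and $E_0$ is a polynomial vector field in $z$, homogeneous of weight $0$, with linear part $A$.
\item $\phi=\phi^*+(\text{weight}>2)$, where $\phi^*=P(z)+x\vartheta(z)$ is homogeneous of weight $2$ and has no pure terms.
\item $\mathcal D\phi^*\equiv2\phi^*$, where $\mathcal D$ generates the real time flow of $E$ on $\{\Real w=0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H=\partial_wX$. Its linear part is $(-2w,\ 2wb-Az)$. A change of coordinates $(w+f(z),z+g(z))$ with $f,g=O(2)$ preserves $\partial_w$, so it transforms $H$ as a vector field. It also preserves $L$ and the property $\phi_x=O(2)$. The monomials of weight $<2$ in $H_1(0,z)$, and of weight $<\omega_k$ in $H_k(0,z)$, are non-resonant and have bounded degree. We remove them degree by degree, as in the Poincar\'e--Dulac theorem. Let $-E_0$ be the weight zero part of $\sum_{k\geq2}H_k(0,z)\partial_k$. On polynomials of weight $m$, all eigenvalues of $E_0+\overline E_0$ have real part $m$.

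\emph{Step 1: $\phi_0=\phi(0,\cdot)$ and all $X_k(0,\cdot)$ have weight at least $2$.} Let $m$ be the minimum of $2$ and the weight of $\phi_0$. Apply \eqref{eq:polydisc} with $r_k=c\tau^{\omega_k/m}$. It shows that each $X_k(0,\cdot)$ has weight at least $m$. Now differentiate the identity $\Imag Xr=0$ along $\partial\Omega$ with respect to $x$:
\[
\Imag\Big((i+\phi_x)Hr+\sum_kX_k\,\partial_x\partial_kr\Big)=0.
\]
Set $x=0$ and $w=\phi_0$. The sum has weight $>m$, because $\partial_x\partial_kr$ vanishes at the origin. If $m<2$ and $P$ is the leading part of $\phi_0$, then the terms of weight $m$ give $(E_0+\overline E_0)P=2P$. This is impossible, so $m=2$.

\emph{Step 2: proof of (1).} On $\partial\Omega\cap\{x=0\}$, Step 1 gives
\[
Xr=\sum_kX_k(0,z)\partial_kr+(\text{weight}\geq4).
\]
Every monomial of the sum has holomorphic weight at least $2$. Since $Xr$ is real, all its terms of weight $<4$ must vanish. The terms of weight $2$ show that $X_1(0,\cdot)$ has weight $>2$. The terms of weight $3$ whose antiholomorphic factor is a variable in $\overline{z'}$ show that $X_k(0,\cdot)$ has weight $>2$ when $\omega_k=1$. Thus $X_k(0,\cdot)$ has weight $>1+\omega_k$ for every $k\geq2$. Now (1) follows by expanding $X$ in powers of $w$.

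\emph{Step 3: proof of (2) and (3).} Change $w$ to $w+f_0(z)+wf_1(z)$, with $f_0$ of weight $2$ and $f_1=O(2)$. In this way we can remove the pure terms of weight $\leq2$ from $\phi$, while preserving (1) and the bound on the weight of $\phi_0$.

If $\phi$ has weight $>2$ there is nothing left to prove. Otherwise let $\phi^*$ be its leading part, of weight $m\in(1,2]$. Substituting $w=ix+\phi$ and using (1), we find
\[
0=2\Imag Xr=\Imag X_1(ix,z)+x(\mathcal D-2)\phi^*+(\text{weight}>m+1).
\]
Hence $(\mathcal D-2)\phi^*\equiv0$. The operator $\mathcal D$ preserves the span of the pure terms, and its eigenvalues in weight $m$ have real part $m$. So $m=2$. There is no $x^2$ term since $\phi_x=O(2)$.
\end{proof}

\subsection{Rescaling along the flow}
For $|\arg W|<3\pi/4$ define
\[
\Theta(W,\zeta)=\exp(-(\log W)E)(1,\zeta).
\]
In the coordinates $(W,\zeta)$ we have $w=1/W$ and $\partial_W=-wE$. The map $\exp(-(\log W)E)$ is the weighted dilation by $1/|W|$ composed with a polynomial automorphism. This automorphism and its inverse have bounded degree and coefficients $O(\log^C|W|)$. So by Proposition~\ref{prop:normalform} there is an $\epsilon\in(0,1)$ such that, for bounded $\zeta$ and large $|W|$,
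\begin{gather}
XW=1+O(|W|^{-\epsilon}),\qquad X\zeta=O(|W|^{-1-\epsilon}),\label{eq:Fatou}\\
|W|^2\,r\circ\Theta=\Real W+O(\log^C|W|).\label{eq:rough}
\end{gather}

Put $\psi_\pm=\phi^*\circ\Theta(\pm i,\cdot)$. By Proposition~\ref{prop:normalform}(3), as $t\to\pm\infty$,
\[
t^2\phi^*(\Theta(it,\zeta))=\psi_\pm(\zeta)+\Real k_t(\zeta),
\]
where $k_t$ is a holomorphic polynomial of bounded degree with coefficients $O(\log^C|t|)$. So for $W=it+O(\log^C|t|)$ we can refine \eqref{eq:rough} to
\begin{equation}\label{eq:fine}
|W|^2\,r\circ\Theta=\Real(W-k_t(\zeta))-\psi_\pm(\zeta)+o(1).
\end{equation}

\begin{lemma}\label{lem:embed}
We have $\psi_+\equiv\psi_-$, and $\Phi_{is}\to p$ on $\Omega$ as $s\to\pm\infty$. Moreover, there is an injective holomorphic map
\[
\Psi:\Omega_+=\{(u,\zeta):\Real u>\psi_+(\zeta)\}\to\Omega
\]
such that $\delta(\Psi(y))\to0$ when $y$ tends to a finite boundary point of $\Omega_+$.
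\end{lemma}

\begin{proof}
Take $W_0>0$ large, and let $V\Subset\Omega$ be a small ball about $\xi_0=\Theta(W_0,0)$. Integrate \eqref{eq:Fatou} along rays and arcs. We find that for $\Real t\geq0$ the set $\Phi_t(V)$ stays in the region where \eqref{eq:Fatou} holds. Further, as $t\to\infty$ in this half plane, $W\circ\Phi_t\sim t$, and $\zeta\circ\Phi_t$ converges uniformly on $V$ to a holomorphic map $\zeta_\infty$ which does not depend on the direction. In particular $\Phi_{is}\to p$ on $V$, and hence on $\Omega$ by Vitali's theorem.

Let $v_0(\xi)\in(0,v(\xi)]$ be the time at which the trajectory of $-X$ from $\xi$ first meets $\partial\Omega$. This function is invariant under $\Phi_{is}$, bounded on $V$, and locally bounded away from zero. Follow the trajectory of $-X$ from $\Phi_{is}(\xi)$, $\xi\in V$, to the boundary. This changes $W$ by $-v_0(\xi)+o(1)$ and $\zeta$ by $O(|s|^{-1})$. So \eqref{eq:rough} gives $\Real W\circ\Phi_{is}=O(\log^C|s|)$ on $V$.

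Let $t=t(s)=\Imag W(\Phi_{is}\xi_0)$. After shrinking $V$, the Borel--Carath\'eodory inequality gives $W\circ\Phi_{is}=it+O(\log^C|t|)$ on $V$. Adjust $k_t$ by an imaginary constant so that it is real at $\zeta(\Phi_{is}\xi_0)$, and put
\[
S_t(u,\zeta)=\Theta(it+k_t(\zeta)+u,\zeta),\qquad(u_s,\zeta_s)=S_t^{-1}\circ\Phi_{is}.
\]
Then $u_s(\xi_0)$ is real. Applying \eqref{eq:fine} at the exit points gives $\Real u_s\to v_0+\psi_\pm\circ\zeta_\infty$ uniformly on $V$. So $u_s$ converges to a holomorphic function $u_\pm$, and
\begin{equation}\label{eq:two}
v_0=\Real u_+-\psi_+\circ\zeta_\infty=\Real u_--\psi_-\circ\zeta_\infty\quad\text{on }V.
\end{equation}

By \eqref{eq:fine}, for large $s>0$ the injective map $\Phi_{-is}\circ S_t$ is defined on any given compact subset of $\Omega_+$, with values in $\Omega$. A subsequential limit $\Psi$ satisfies $\Psi\circ(u_+,\zeta_\infty)=\mathrm{id}$ on $V$. By Hurwitz's theorem $\Psi$ is injective and open, so its image lies in $\Omega$. Also $\zeta_\infty$ is a submersion. Hence \eqref{eq:two} shows that $\psi_+-\psi_-$ is pluriharmonic.

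Finally, $S_t^*X\to\partial_u$ by \eqref{eq:Fatou}. Together with \eqref{eq:fine}, this gives $v_0\circ\Phi_{-is}\circ S_t\to\Real u-\psi_+$ on $\Omega_+$. As $v_0$ is locally bounded away from zero, the last assertion follows.
\end{proof}

\begin{lemma}\label{lem:balanced}
$\vartheta=0$, and $P$ is a balanced polynomial which is positive away from the origin.
\end{lemma}

\begin{proof}
The map $\exp(i\pi E)$ takes $\Theta(i,\zeta)$, where $x=-1$, to $\Theta(-i,\zeta)$, where $x=1$. On the $z$ variables it acts as $g=\exp(i\pi E_0)$ followed by a translation $T$ in $z'$. So $\psi_+\equiv\psi_-$ says that
\begin{equation}\label{eq:mono}
P-\vartheta\equiv(P+\vartheta)\circ T\circ g.
\end{equation}
The terms of weight $2$ give $P\circ g=P$. Proposition~\ref{prop:normalform}(3) gives $(E_0+\overline E_0)P=2P$.

Decompose $P$ according to the joint generalized eigenvalues $(\lambda,\lambda')$ of the commuting operators $E_0,\overline E_0$. The numbers $\Real\lambda$ and $\Real\lambda'$ are the holomorphic and antiholomorphic weights of the corresponding component. Both are positive, since $P$ has no pure terms. The two identities give $\lambda+\lambda'=2$ and $\lambda-\lambda'\in2\mathbb Z$. Hence $\lambda=\lambda'=1$.

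In particular $\partial P/\partial z'$ is antiholomorphic, so $P\circ T\equiv P$. Since $\vartheta$ has weight $1$ and no pure terms, it does not involve $z'$. Now Proposition~\ref{prop:normalform}(3) and \eqref{eq:mono} give $(E_0+\overline E_0)\vartheta=\vartheta$ and $\vartheta\circ g=-\vartheta$. A non-zero component of $\vartheta$ would have $\lambda+\lambda'=1$ and $\lambda-\lambda'$ odd. Then $\lambda$ would be an integer with $0<\Real\lambda<1$. So $\vartheta=0$.

Thus $\Omega_+$ is polynomially equivalent to $\{\Real u>P(z)\}$. If $P(z)\leq0$ for some $z\neq0$, this domain contains the entire curve $t\mapsto(1,(e^{\omega_kt}z_k)_k)$. That is impossible, since $\Psi$ is bounded and injective. So $P>0$ away from the origin. Restricting to the $z_k$-axis shows that $m_k=1/\omega_k$ is an integer.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}
Identify $\Omega_+$ with $\{\Real u>P(z)\}$. We first show that $\Psi$ is onto. The function $f=1/(1+u\circ\Psi^{-1})$ has positive real part on $\Psi(\Omega_+)$. By Lemma~\ref{lem:embed} and the properness of $P$, it tends to zero at any boundary point of $\Psi(\Omega_+)$ in $\Omega$. By Rad\'o's theorem, its extension by zero is holomorphic on $\Omega$. By the minimum principle for $\Real f$, this extension has no zeros. So $\Psi(\Omega_+)=\Omega$, and $\Omega$ is biholomorphic to a polynomial ellipsoid.

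Next we show that $p$ has finite type. If $w$ is given weight $2$, then the leading part of $r$ is $\Real w-P(z)$. For a non-constant holomorphic curve $\sigma=(w,z)$ through $p$, let
\[
m=\min\big(\ord w,\ \min_k2m_k\ord z_k\big).
\]
The part of $r\circ\sigma$ of degree $m$ is $\Real(w_0\zeta^m)-P(z_0)|\zeta|^m$ for some $(w_0,z_0)\neq0$. This is not identically zero. So the type at $p$ is at most $2\max m_k$.

Finally, let $I\subset\partial\Omega$ be the set of points of infinite type. It is compact, because finite type is an open condition on a smooth real hypersurface \cite{DA82}. It is invariant under $\Phi_{is}$, because these diffeomorphisms of $\overline\Omega$ have holomorphic Taylor series.

Suppose $q\in I$. The non-constant holomorphic curve $t\mapsto\Phi_t(q)$ tends to $p\notin I$, so it does not lie in $\partial\Omega$. Choose $t$ with $y=\Phi_t(q)\in\Omega$. Then $\Phi_{is}(y)$ stays in the compact set $\Phi_t(I)$. This set does not contain $p$, since $\Phi_t$ is injective on $\overline\Omega$ and fixes $p$. That contradicts Lemma~\ref{lem:embed}, so $I=\emptyset$. \qed

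\section{Proof of Theorem~\ref{thm:main}}

Assume (1), and let $\varphi_j(o)\to q$, where $q$ lies on no analytic disc in $\partial\Omega$. By H.~Cartan's theorem, a subsequence of $\varphi_j$ converges to a holomorphic map $\Omega\to\partial\Omega$. By the choice of $q$ this map is constant. Theorems~\ref{thm:exist} and~\ref{thm:rigid} now give (2) and (3).

A point of finite type lies on no analytic disc in the boundary, so (2) implies (1).

Assume (3), and let $F:\Ec\to\Omega$ be a biholomorphism. Then $\Ec$ contains no non-constant entire curve, so it is bounded with smooth boundary. The flow \eqref{eq:modelflow} has Jacobian $(1+t(1-w))^{-2-\sum1/m_k}$. Its generator is therefore a translation field on $\Ec$. Apply Corollary~\ref{cor:distortion} to $F$ and $F^{-1}$, and use the lower bound for $\delta\circ\Phi_t$ in Lemma~\ref{lem:v}(3). These show that (T2) and (T3) persist when the field is pushed forward by $F$. So $\Omega$ has a translation field, and Theorem~\ref{thm:rigid} gives (2). \qed

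\begin{thebibliography}{FIK96}

\bibitem[Ba86]{Ba86} D.~E. Barrett, \emph{Regularity of the Bergman projection and local geometry of domains}, Duke Math. J. 53 (1986), 333--343.

\bibitem[Be85]{Be85} E.~Bedford, \emph{Action of the automorphisms of a smooth domain in $\Cb^n$}, Proc. Amer. Math. Soc. 93 (1985), 232--234.

\bibitem[BP91]{BP91} E.~Bedford and S.~Pinchuk, \emph{Domains in $\Cb^{n+1}$ with noncompact automorphism group}, J. Geom. Anal. 1 (1991), 165--191.

\bibitem[BP94]{BP94} E.~Bedford and S.~Pinchuk, \emph{Convex domains with noncompact groups of automorphisms}, Mat. Sb. 185 (1994), 3--26.

\bibitem[BP98]{BP98} E.~Bedford and S.~Pinchuk, \emph{Domains in $\Cb^2$ with noncompact automorphism groups}, Indiana Univ. Math. J. 47 (1998), 199--222.

\bibitem[Bel81]{B81} S.~Bell, \emph{Biholomorphic mappings and the $\overline\partial$-problem}, Ann. of Math. 114 (1981), 103--113.

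\bibitem[BK94]{BK94} D.~Burns and S.~G. Krantz, \emph{Rigidity of holomorphic mappings and a new Schwarz lemma at the boundary}, J. Amer. Math. Soc. 7 (1994), 661--676.

\bibitem[DA82]{DA82} J.~P. D'Angelo, \emph{Real hypersurfaces, orders of contact, and applications}, Ann. of Math. 115 (1982), 615--637.

\bibitem[DF78]{DF78} K.~Diederich and J.~E. Forn{\ae}ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. 107 (1978), 371--384.

\bibitem[Fr89]{F89} S.~Frankel, \emph{Complex geometry of convex domains that cover varieties}, Acta Math. 163 (1989), 109--149.

\bibitem[FIK96]{FIK96} S.~Fu, A.~V. Isaev, and S.~G. Krantz, \emph{Examples of domains with non-compact automorphism groups}, Math. Res. Lett. 3 (1996), 609--617.

\bibitem[GR07]{GR07} X.~Gong and J.-P. Rosay, \emph{Differential inequalities of continuous functions and removing singularities of Rado type for $J$-holomorphic maps}, arXiv:0708.1726.

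\bibitem[GK93]{GK93} R.~E. Greene and S.~G. Krantz, \emph{Techniques for studying automorphisms of weakly pseudoconvex domains}, Several Complex Variables (Stockholm, 1987/1988), Princeton Univ. Press, 1993, 389--410.

\bibitem[Har08]{Ha08} P.~S. Harrington, \emph{The order of plurisubharmonicity on pseudoconvex domains with Lipschitz boundaries}, Math. Res. Lett. 15 (2008), 485--490.

\bibitem[Har64]{Ha64} P.~Hartman, \emph{Ordinary Differential Equations}, Wiley, 1964.

\bibitem[H\"o90]{H90} L.~H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem[IK99]{IK99} A.~V. Isaev and S.~G. Krantz, \emph{Domains with non-compact automorphism group: a survey}, Adv. Math. 146 (1999), 1--38.

\bibitem[KR81]{KR81} N.~Kerzman and J.-P. Rosay, \emph{Fonctions plurisousharmoniques d'exhaustion born\'ees et domaines taut}, Math. Ann. 257 (1981), 171--184.

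\bibitem[KY11]{KY11} K.-T. Kim and J.-C. Yoccoz, \emph{CR manifolds admitting a CR contraction}, J. Geom. Anal. 21 (2011), 476--493.

\bibitem[Ki12]{K12} S.-Y. Kim, \emph{Domains with hyperbolic orbit accumulation boundary points}, J. Geom. Anal. 22 (2012), 90--106.

\bibitem[Ro79]{R79} J.-P. Rosay, \emph{Sur une caract\'erisation de la boule parmi les domaines de $\Cb^n$ par son groupe d'automorphismes}, Ann. Inst. Fourier 29 (1979), 91--97.

\bibitem[Siu74]{S74} Y.-T. Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. 27 (1974), 53--156.

\bibitem[St84]{St84} E.~J. Straube, \emph{Harmonic and analytic functions admitting a distribution boundary value}, Ann. Scuola Norm. Sup. Pisa 11 (1984), 559--591.

\bibitem[Ve09]{V09} K.~Verma, \emph{A characterization of domains in $\Cb^2$ with noncompact automorphism group}, Math. Ann. 344 (2009), 645--701.

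\bibitem[Wo77]{W77} B.~Wong, \emph{Characterization of the unit ball in $\Cb^n$ by its automorphism group}, Invent. Math. 41 (1977), 253--257.

\bibitem[Zi15]{Z15} A.~Zimmer, \emph{Characterizing domains by the limit set of their automorphism group}, arXiv:1506.07852.

\bibitem[Zi17]{Z17} A.~Zimmer, \emph{The automorphism group and limit set of a bounded domain I: the finite type case}, arXiv:1712.10249.

\end{thebibliography}

\end{document}
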